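\documentclass[12pt]{article}
\usepackage{geometry,amsthm,amsmath,amssymb,mathrsfs,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cQ}{\mathscr Q}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fS}{\mathfrak S}
\newcommand{\by}{\mathbf y}
\newcommand{\tC}{\widetilde C}
\newcommand{\hc}{\widehat c}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Pic}{Pic}

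\begin{document}
\title{An all-genus Landau-Ginzburg mirror theorem\\ for non-abelian symmetry groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $w$ be an invertible polynomial and let $S$ be any group of permutations of its variables that preserves it. We prove a mirror theorem for the group $G_w\rtimes S$, in all genera and all sectors, as an equality of cohomology classes before push-forward to the moduli space of curves. It says that a finite Fourier transform takes the virtual class of $w$ to the $B$-model of $w^T$ on admissible $(G_{w^T}\rtimes S)$-covers. This $B$-model is given by an explicit integral over smooth curves, and we show, without semisimplicity, that its axioms determine it on stable curves.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A Landau-Ginzburg model consists of a quasihomogeneous polynomial with an isolated critical point and a finite group of its symmetries. Its $A$-model invariants are integrals of a virtual class on a moduli space of spin curves \cite{FJR,PV}. When the group is trivial, its $B$-model invariants come from Saito's primitive forms and Givental's formula. Mirror symmetry exchanges the two. For an invertible polynomial the mirror is the Berglund-H\"ubsch transpose:
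\[
w=\sum_{i=1}^n\prod_{j=1}^n x_j^{a_{ij}},\qquad w^T=\sum_{j=1}^n\prod_{i=1}^n y_i^{a_{ij}}.
\]
Write $G_w$ for the group of all diagonal symmetries of $w$. Extending \cite{HLSW}, He, Polishchuk, Shen and Vaintrob proved the following.

\begin{thm}[{\cite[Theorem 1.3]{HPSV}}]\label{thm-hpsv}
For every invertible $w$, the correlators of the matrix factorization (MF) theory of $(w,G_w)$ agree in all genera with the Saito-Givental correlators of $w^T$, for a suitable primitive form.
\end{thm}

Mirror symmetry is expected for many more groups. Let $G'\subset G_w$ contain the grading element $J$, let $G'^T\subset G_{w^T}$ be its annihilator, and let $S$ be a group of permutations preserving $w$ and $G'$. The Berglund-H\"ubsch-Henningson-Takahashi duality \cite{EG} pairs
\[
(w,\;G'\rtimes S)\qquad\text{with}\qquad (w^T,\;G'^T\rtimes S).
\]
For $S=1$ the state spaces were matched by Krawitz \cite{Kr}, and many Frobenius algebras in \cite{FJJS}. Basalaev \cite{Ba} treats the Frobenius manifolds of ADE singularities, and He and Li \cite{HL} treat $x^p+y^q$ in all genera. For $S\ne1$ there are comparisons of Euler characteristics and state spaces \cite{EG,PWW,BI}. The higher genus results just quoted rely on semisimplicity and the Givental-Teleman reconstruction \cite{Te}. This is not available in general, for example for the quintic.

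In this paper we treat all these groups at once. We keep the virtual class on the moduli space of $(G_w\rtimes S)$-spin curves, where it restricts to the class of every subgroup. Its mirror lives on the moduli space of admissible covers.

For a polynomial $f$ on a space $V$ with a finite symmetry group $K$, a $K$-cover of a smooth curve $C$ turns $V$ into a flat bundle. The $B$-model class of this cover is the finite-dimensional integral
\[
\int_{H^*(C,V)}\varphi_1(y(z_1))\cdots\varphi_r(y(z_r))\,\exp\int_C f(y),
\]
made precise in \eqref{eq-integral}. By a \emph{$B$-model} we mean an extension of these classes to nodal curves that keeps their product rule and their Schwinger-Dyson equation, and factors at nodes through the residue pairing (Definition~\ref{df-B}). The key step is that there is at most one.

\begin{thm}[Reconstruction]\label{thm-rec}
Let $f$ be any quasihomogeneous polynomial with an isolated critical point, and let $K$ be any finite linear group preserving $f$ and the weights. For given lifts $\cQ_k$ of the Milnor rings of the fixed subspaces, the pair $(f,K)$ has at most one $B$-model.
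\end{thm}

Fix an $S$-cover of a smooth curve. The spin structures over it form a torsor under a finite abelian group, whose characters are the lifts of the cover to $G_{w^T}\rtimes S$. So the virtual class $c$ has a Fourier transform $\hc$, which is a class on the space of such lifts. Our main result identifies it.

\begin{thm}[Non-abelian mirror symmetry]\label{thm-main}
Let $w$ be invertible, let $S$ be any group of permutations of the variables preserving $w$, and put $K=G_{w^T}\rtimes S$. Let the lifts $\cQ_k$ be spanned by standard monomials. Then the $B$-model $\Omega$ of $(w^T,K)$ exists, and the virtual class $c$ of $(w,G_w\rtimes S)$ satisfies
\[
\hc=\nu\,\Omega
\]
for all genera and all insertions, on the compactified moduli spaces. Here $\nu$ is a flat isomorphism between the lines in which the two sides take values, and it does not depend on the insertions. On stable curves the Fourier transform is invertible, so the identity determines $c$.
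\end{thm}

\begin{crl}\label{crl-sub}
For every dual pair as above, in all genera and all sectors, the average of the virtual class over the $(G'\rtimes S)$-spin structures is a sum of $B$-model classes over the covers that come from $(G'^T\rtimes S)$-covers. The precise formula is \eqref{eq-sub}.
\end{crl}

For $S=1$ and the states of \cite{HPSV}, the class $c$ is the MF class up to sign (Proposition~\ref{prop-mf}). The value of $\hc$ on the trivial cover is then the push-forward of $c$, up to normalization. Thus Theorem~\ref{thm-hpsv} computes the integrals of one Fourier coefficient, while Theorem~\ref{thm-main} identifies every coefficient as a class, for every $S$. Our proof does not use Theorem~\ref{thm-hpsv}. We rely on it only to know that $\Omega$ has the Saito-Givental correlators on the trivial cover.

Several ingredients are borrowed. The topological virtual class follows Witten and Mochizuki \cite{Wi,Mo} and uses the data of \cite{PV}; a related treatment of broad sectors is in \cite{KL2}. Colliding markings come from \cite{Ha} and from wall-crossing \cite{RR}. The mirror variables are the vortex operators of Hori and Vafa \cite{HV}. The integral is a finite-dimensional form of the construction in \cite{AKSZ}, and its version in families uses twisted classes of Kawazumi-Morita type. Field theories on admissible covers were introduced in \cite{JKK}. The Fourier transform is the electric-magnetic duality of finite gauge theory \cite{FT}.

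The theorem has limits. It does not cover general non-invertible polynomials or non-monomial symmetries. Existence of the $B$-model on nodal curves is deduced from the $A$-model, and we do not compare it with categorical constructions. For broad states outside the state space of \cite{HPSV}, the virtual class means the topological class of Section~\ref{sec-A}.

\subsection*{Plan of the paper}
Section~\ref{sec-pre} fixes notation. Section~\ref{sec-B} defines the $B$-model and proves Theorem~\ref{thm-rec}. Section~\ref{sec-A} constructs the virtual class with colliding markings. Section~\ref{sec-mirror} shows that its Fourier transform is a $B$-model. One intersection number is computed in the appendix.

\section{Preliminaries}\label{sec-pre}

Cohomology has complex coefficients, and odd objects obey the Koszul sign rule.

\subsection{Invertible polynomials}

As in \cite{HPSV}, $w$ is a sum of Fermat, chain and loop polynomials with exponents $a_i\ge2$. We write
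\[
w=\sum_i x_i^{a_i}x_{\tau(i)},\qquad w^T=\sum_i y_i^{a_i}y_{\tau^{-1}(i)},
\]
where $\tau$ is a partially defined injection and undefined factors are omitted. Put $E=(a_{ij})$, $G=G_w$ and $H=G_{w^T}$. The groups $G$ and $H$ are dual, with $e^{2\pi i\theta}$ and $e^{2\pi i\lambda}$ pairing to $e^{2\pi i\lambda^TE\theta}$.

A set $F$ of indices is \emph{closed} if $\tau(F)\subset F$. Then $w_F=w|_{\C^F}$ is invertible, and we write $G_F$ for its diagonal group. For $h\in H$ the set $F(h)=\{i:h_i\neq1\}$ is closed.

A superscript on a polynomial, other than $T$, denotes restriction to a fixed subspace, and $\mu$ is the Milnor number. We use the \emph{standard monomials} of \cite[Section 3.1]{HPSV} and the following facts of Kreuzer and Krawitz (see there and \cite{Kr}).
\begin{itemize}
\item[(K1)] The standard monomials $y^m$ form a basis of the Milnor ring of $w^T$, and they satisfy $E^{-1}(m+\mathbf 1)\in[0,1]^n$. The socle has exponent $E\mathbf 1-2\cdot\mathbf 1$.
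\item[(K2)] For $F=F(h)$, the character $h$ of $G_F$ occurs exactly once in the space of top forms on $\C^F$ modulo $dw_F$. Also $\sum_{\gamma\in G}\mu(w^\gamma)=\sum_{h\in H}\mu((w^T)^h)$.
\end{itemize}

The group $S$ commutes with $\tau$. For a subgroup $S'\subset S$, the polynomial $w^{S'}$ has one variable for each orbit. After rescaling the variables it is again invertible; a loop may become a shorter loop or a Fermat monomial $x^{a+1}$. Orbits related by $\tau$ have equal size, so the transpose of $w^{S'}$ is $(w^T)^{S'}$.

Let $k\in H\rtimes S$ lie over $s\in S$. The products of its diagonal entries along the orbits of $s$ form a diagonal symmetry $h$ of $(w^T)^s$, and $(w^T)^k=((w^T)^s)^h$ up to rescaling. In particular $(w^T)^k$ has standard monomials.

\subsection{Curves with colliding points}\label{sec-curves}

Let $K$ be a finite group. A \emph{$K$-curve} is a balanced twisted nodal curve $C$ with a $K$-torsor whose total space is a scheme, that is, an admissible $K$-cover \cite{ACV}. The stacky points of its smooth locus are marked and are called \emph{twisted}. We also mark \emph{ordinary} points of the smooth locus. These may coincide with each other and with twisted points.

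Let $\fB$ be the stack of connected $K$-curves of genus $g$ with $t$ twisted and $r$ ordinary points, where $t+r\geq1$. We impose the usual stability condition, but count coincident points separately. This is a smooth Artin stack of finite type. The locus where the points are distinct is the usual space of pointed admissible covers.

A \emph{tail} is a subcurve of genus $0$ that is cut off by one node and has at most one twisted point. A \emph{leaf} is an irreducible tail. When $g=0$ and $t\le2$, we fix one marked point, twisted if possible, and do not count the component containing it as a leaf.

If $g=0$ and $t\le3$, the curves without leaves are smooth. In all other cases they form a smooth proper Deligne-Mumford stack, which covers Hassett's space \cite{Ha} with weight $3/4$ at twisted points and a small weight at ordinary points. Its nodal locus is a normal crossing divisor.

\begin{lem}\label{lem-leaf}
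A class on $\fB$ with coefficients in a local system is zero if it vanishes on the curves without leaves and on the stack of curves with a chosen leaf. The same holds on the open substack where every node cuts off a tail.
\end{lem}

\begin{proof}
Let $U_m$ be the open substack where each leaf has at least $m$ marked points. Then $U_2$ is everything, and for large $m$ the curves in $U_m$ have no leaves. Stratify $U_m\setminus U_{m+1}$ by the number of leaves with exactly $m$ points. Each stratum is smooth, and its normal directions smooth the nodes of these leaves.

Scaling retracts a stratum onto the locus where the points on each such leaf coincide. There, rotation of the leaves is a torus of automorphisms, and it acts on the normal bundle with nonzero weights. Hence multiplication by the Euler class is injective \cite[\S13]{AB}. By the Gysin sequence, a class that vanishes on a closed stratum and on its complement is zero. Now add the strata one at a time.
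\end{proof}

\subsection{Weights}

We use mixed Hodge theory \cite{De,Sa} with coefficients of finite monodromy. Let $X$ be a smooth proper Deligne-Mumford stack.
\begin{itemize}
\item[(W1)] Let $X^\circ$ be the complement of a normal crossing divisor. The classes in $H^d(X)$ that vanish on the normalization of the divisor form $\mathrm{gr}^W_dH^d_c(X^\circ)$.
\item[(W2)] Let $Z\to X$ be a morphism with $Z$ proper. A class on $X$ that vanishes on $Z$ vanishes on the image of $Z$, and hence near that image.
\end{itemize}
Both follow from \cite[III, 8.2.5--8.2.7]{De}. We also use that the Leray spectral sequence of a smooth projective map degenerates, and that polarizable variations of Hodge structure are semisimple.

\section{The $B$-model and its reconstruction}\label{sec-B}

In this section $f$ is any polynomial of weight $1$ on $V=\bigoplus V_q$ with an isolated critical point at the origin. The coordinates on $V_q$ have weight $q>0$. The finite group $K$ preserves $f$ and the grading. The restriction of $f$ to the fixed space of a subgroup again has an isolated critical point.

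We fix graded complements $\cQ_k=\cQ_{k^{-1}}\subset\C[V^k]$ to the Jacobian ideals of the $f^k$, compatible with conjugation. They play the role of the primitive form.

\subsection{The integral}

Let $C$ be a smooth $K$-curve, and write $V$ also for the associated flat bundle. View $\cV=H^*(C,V)$ as a superspace. Let $\mathcal O$ be its ring of polynomial functions, where coordinates on $H^j(C,V_q)$ have weight $2q-j$. The function $\cI(y)=\int_Cf(y)$ has weight $0$. Put
\[
\cD=\mathcal O\Big/\sum_{v\in\cV}(\partial_v+\partial_v\cI)\,\mathcal O .
\]
The image $[\Phi]\in\cD$ of a polynomial is the algebraic form of $\int\Phi\,e^{\cI}$. Let $d_0=\sum_q(2q-1)\,e(C,V_q)$, where $e$ denotes the Euler characteristic.

\begin{lem}\label{lem-line}
The space $\cD$ is a line of weight $-d_0$.
\end{lem}

\begin{proof}
Both $H^0$ and $H^2$ are identified with the space $V'$ of monodromy invariants. Write $y=(u,\psi,u')$ according to degree, and let $g_i$ be the partial derivatives of $f|_{V'}$. Then
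\[
\cI=\sum_i u'_ig_i(u)+\cI_2(u,\psi),
\]
where $\cI_2$ is quadratic in the odd variables $\psi$. Multiplication by the polynomial $e^{\cI_2}$ removes $\cI_2$ from the relations. The odd derivatives then leave only the top coefficient in $\psi$.

The ring $\C[u]$ is free over $\C[g]$. So the map
\[
\varphi(u)\,u'^{\,m}\longmapsto(-1)^{|m|}m!\;\varphi\Big/\prod_i g_i^{m_i+1}
\]
identifies the cokernel of the operators $\partial_{u'_i}+g_i$ with the top local cohomology of $\C[u]$ at the origin. The remaining operators become the derivatives $\partial_{u_i}$. Their cokernel is a line, detected by the residue. It is spanned by the Hessian of $f|_{V'}$ times the product of all odd coordinates, and this has weight $-d_0$.
\end{proof}

Thus $[\Phi]$ is computed by a Berezin integral followed by a Grothendieck residue, and $\cD$ is a product of powers of the lines $\det H^j(C,V)$. In families $\cD$ has finite monodromy \cite[II, 4.2.8]{De}. It extends to nodal $K$-curves, because the local monodromy on $H^*(C,V)$ is unipotent.

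Let $\cD_k$ be the line of a sphere with monodromies $k$ and $k^{-1}$. By the proof above,
\[
\eta_k:\cQ_k\ot\cQ_k\to\cD_k,\qquad \varphi\ot\varphi'\mapsto[\varphi\varphi'],
\]
is the residue pairing of $f^k$. In particular it is nondegenerate.

An \emph{insertion} at an ordinary point $z$ is a polynomial on the fiber $V_z$. At a twisted point with monodromy $k$ it is a polynomial on $V^k$. Insertions form local systems on $\fB$. A class depending on insertions, with values in a line $\cE$, means a class with coefficients in the multilinear maps from insertions to $\cE$.

For a family $\pi$ of smooth curves, choose a splitting of $R\pi_*V$ into its cohomology sheaves. By adjunction it gives a class $\by$ on the total space with coefficients in $V\ot\cV^\vee$. For insertions $\varphi_l$ at the marked points $z_l$, put
\begin{equation}\label{eq-integral}
\Omega^{\rm sm}(\varphi_1,\varphi_2,\dots)=\Big[\prod_l\varphi_l(\by(z_l))\,\exp\big(\pi_*f(\by)-\cI\big)\Big].
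\end{equation}
The exponent has positive cohomological degree. By Lemma~\ref{lem-line}, the result is concentrated in degree
\begin{equation}\label{eq-degree}
d=d_0+2\sum_l\operatorname{wt}\varphi_l .
\end{equation}

\subsection{The axioms}

\begin{df}\label{df-B}
A \emph{$B$-model} of $(f,K)$ is a collection of $\cD$-valued classes $\Omega$ on the stacks $\fB$ with the following properties.
\begin{itemize}
\item[(B1)] The classes have degree \eqref{eq-degree} and are symmetric in the ordinary points.
\item[(B2)] \emph{Product rule.} Suppose that an ordinary point coincides with another marked point and can be deleted without losing stability. On this locus the two insertions can be replaced by their product. At a twisted point the product is restricted to $V^k$.
\item[(B3)] \emph{Schwinger-Dyson equation.} Let the twisted points carry the insertion $1$. Let $z$ be one more ordinary point, and let $\Delta_l$ be the diagonal $z=z_l$. For $v\in V_z$,
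\[
\Omega(\partial_vf,\varphi_1,\dots,\varphi_r)+\sum_l\Delta_{l*}\Delta_l^*\,\Omega(1,\varphi_1,\dots,\partial_v\varphi_l,\dots,\varphi_r)=0 .
\]
\item[(B4)] Over smooth curves, $\Omega=\Omega^{\rm sm}$.
\item[(B5)] \emph{Gluing.} On curves $C$ with a chosen node of monodromy $k$ and partial normalization $C'$,
\[
\Omega_C(\dots)=\iota\,\Omega_{C'}(\dots,\eta_k^{-1}).
\]
The class of a disconnected curve is the product over its connected components. Here $\iota:\cD_{C'}\ot\cD_k^{-1}\to\cD_C$ is some flat isomorphism that does not depend on the ordinary points. If the node cuts off a tail, then the tail has line $\cD_k$ and the other side has line $\cD_C$; in this case $\iota$ is the identity.
\end{itemize}
\end{df}

\subsection{Smooth curves}

Let $\cY$ be a connected component of the stack of smooth $K$-curves with three ordinary points, called base points. Let $X_N\to\cY$ be the $N$th fibered power of the universal curve.

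An \emph{elementary system} is a collection of classes on all the $X_N$, with values in a line $\cE$ of finite monodromy on $\cY$, of the following kind. The insertions are $1$ at the twisted and base points, and are $1$ or linear at the other points. We require (B1), the case $1\cdot1=1$ of (B2), and (B3). In (B3), a nonlinear insertion means a restriction of linear insertions to a diagonal.

A collection satisfying (B1)--(B3) gives elementary systems. By (B2) it is recovered from these insertions by restriction to diagonals, both over smooth curves and over curves without leaves.

\begin{lem}\label{lem-rigid}
\begin{enumerate}
\item[(i)] On a fixed curve, the solutions of these equations, with no condition on the degree, correspond to linear maps $\cD\to\cE$. All of them have degree \eqref{eq-degree}.
\item[(ii)] An elementary system that vanishes on one fiber is zero.
\item[(iii)] Suppose that $\cY$ is a noncompact Deligne-Mumford stack. Then every elementary system in the groups $\mathrm{gr}^W_dH^d_c(X_N)$ is zero.
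\end{enumerate}
\end{lem}

\begin{proof}
(i) By the K\"unneth formula, symmetric classes on the powers of $C$ are the moments of an $\cE$-valued functional on the polynomial functions on $\cV\oplus H^*(C)$. The second summand, with coordinate $\varepsilon$, accounts for the insertion $1$. The product rule says that the functional kills the ideal generated by $\varepsilon^2-\varepsilon$ and $\varepsilon_0-1$, where $\varepsilon_0$ is the component of degree zero. This is the ideal of the point $\varepsilon=1$. So the functional is defined on $\mathcal O$.

Pair (B3), in the variable $z$, with a class $v\in H^*(C,V)$. The result says that the functional kills the image of $\partial_v+\partial_v\cI$. Now apply Lemma~\ref{lem-line}.

(ii) Let $j$ be the least integer such that some class of the system has a nonzero term in $H^j(\cY,R^{d-j})$ of the Leray filtration. By assumption $j>0$. The equations are built from pull-backs and Gysin maps over $\cY$. They therefore induce morphisms of polarizable variations on the $R^{d-j}$, and these morphisms kill the leading terms.

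By (i), the morphisms have no common kernel on a fiber. Hence the projection to any one $R^{d-j}$ vanishes on the common kernel of finitely many of them. By semisimplicity it factors through these finitely many morphisms. So all leading terms vanish, a contradiction.

(iii) The same argument applies to $\mathrm{gr}^W_dH^j_c(\cY,R^{d-j})$, since $\mathrm{gr}^W$ is exact. The case $j=0$ cannot occur, because $H^0_c(\cY,R^d)=0$.
\end{proof}

\begin{prop}\label{prop-smooth}
Over smooth curves, every collection of $\cE$-valued classes satisfying (B1)--(B3) equals $\nu\,\Omega^{\rm sm}$ for a unique flat map $\nu:\cD\to\cE$.
\end{prop}

\begin{proof}
The classes \eqref{eq-integral} clearly satisfy (B1) and (B2). By the Leray-Hirsch theorem, there is a class $\by^*$ with coefficients in $V^\vee\ot\cV$ such that
\[
\langle\by^*(z),\by(z')\rangle=\Delta_*(\mathrm{id}_V).
\]
Let $\partial$ be differentiation in the direction $\by^*(z)$. It sends $\varphi(\by(z'))$ to $\Delta_*d\varphi(\by)$, and it sends $\pi_*f(\by)$ to $df(\by(z))$. So the left side of (B3) is the bracket of $\partial+\partial\cI$ applied to the integrand, which is zero.

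On a fiber, $\Omega^{\rm sm}$ corresponds to the identity of $\cD$. Lemma~\ref{lem-rigid}(i) now gives $\nu$, and part (ii) gives the equality. In particular \eqref{eq-integral} does not depend on the splitting.
\end{proof}

\subsection{Reconstruction}

\begin{proof}[Proof of Theorem~\ref{thm-rec}]
Let $\Omega$ and $\Omega'$ be two $B$-models, and put $\delta=\Omega'-\Omega$. We use induction on $3g+t$.

It is enough to prove that $\delta=0$ on curves without leaves. Indeed, on a curve with a chosen leaf, (B5) expresses each model through its class on the leaf and its class on the rest. The classes on the leaf agree by (B4). The rest has the same $g$ and $t$ but fewer marked points. So Lemma~\ref{lem-leaf} and induction on the number of points give $\delta=0$ on $\fB$. This settles the cases $g=0$, $t\le3$.

In the other cases, let $\overline X_N\to\overline\cY$ be the compactification of $X_N\to\cY$ by curves without leaves. Normalizing a node of such a curve gives connected components with smaller $3g+t$. For a nonseparating node the value drops by at least $1$. For a separating node, each side has $3g_i+t_i\ge2$ before the new point is marked, and the new point adds at most $1$.

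Fix a connected component of the stack of $K$-curves with a chosen node that does not cut off a tail. By induction and (B5), we have $\Omega'=\lambda\Omega$ over it. The constant $\lambda=\iota'/\iota$ is the same for all $N$. The image of this locus in $\overline X_N$ contains the whole fiber over a nodal point of $\overline\cY$. By (W2), $\Omega'=\lambda\Omega$ on the nearby smooth fibers. There both models equal $\Omega^{\rm sm}$, which is nonzero for suitable linear insertions. Hence $\lambda=1$.

So $\delta$ vanishes on the normalized boundary of every $\overline X_N$. By (W1) it is an elementary system in $\mathrm{gr}^W_dH^d_c(X_N)$. Since $\cY$ is not compact, Lemma~\ref{lem-rigid}(iii) gives $\delta=0$.
\end{proof}

\section{The $A$-model}\label{sec-A}

From now on $f=w^T$ and $K=H\rtimes S$.

\subsection{A localized Euler class}

Let $\pi:C\to Y$ be a family of twisted curves, and let $\cF$ be a vector bundle on $C$. Let $W:\cF\to\omega_\pi(R_0)$ be a polynomial map, where $R_0$ is a relative effective divisor in the smooth non-stacky locus. Assume that at the generic points of each fiber the only critical point of $W$ is $0$.

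Our bases are proper and quasi-finite over quotient stacks. By Totaro's approximation and Jouanolou's device, it suffices to work, compatibly with base change, over Deligne-Mumford stacks with affine coarse space.

Choose $\cF_0\subset\cF(-R_0)$ with $\cF/\cF_0$ finite and flat over $Y$. The sum of the residues of $W$ is a function $\rho$ on the bundle $U=\pi_*(\cF/\cF_0)$. Represent $R\pi_*\cF$ by a map of bundles $\beta:A\to B$, and the evaluation by a surjection $Z:A\to U$. On each fiber, Serre duality embeds $\operatorname{Hom}(\cF_0,\omega)$ in $B^\vee$.

Call a continuous map $\alpha:A\to B^\vee$ over $Y$ \emph{admissible} if
\[
\langle\alpha(x),\beta x\rangle=\rho(Zx)\ \text{ for all }x,\qquad \alpha(x)=dW(x)\ \text{ when }\beta x=0 .
\]
These conditions are convex.

Admissible maps exist locally on $Y$. To see this, take a sufficiently ample sum $\Sigma$ of disjoint sections away from the nodes and from the support of $\cF/\cF_0$. Put $A=\pi_*\cF(\Sigma)$ and $B=\pi_*(\cF(\Sigma)|_\Sigma)$. Split $x=x_++x_-$ near $\Sigma$ into regular and polar parts, and set
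\[
\langle\alpha(x),b\rangle=-\Res_\Sigma\int_0^1dW(x_++ux_-)(b)\,du .
\]
The first condition is the residue theorem. The second holds by construction and fixes our sign for Serre duality.

Any two presentations $(A,B,\beta,Z)$ become isomorphic after adding summands $[N\xrightarrow{=}N]$, and admissible maps extend to such sums and restrict from them. A partition of unity therefore gives a global admissible $\alpha$.

A Hermitian metric turns $\alpha$ into a map $\bar\alpha:A\to B$. Suppose that $\beta x+\bar\alpha(x)=0$ and $\re\rho(Zx)\ge0$. Since $\rho(Zx)=-|\alpha(x)|^2$, we get $\beta x=0$ and $dW(x)=0$, so $x=0$. For a class $v$ on $U$ with support in $\{\re\rho\ge0\}$, we can therefore define
\begin{equation}\label{eq-class}
c_\cF(v)=\int_{A/Y}(\beta+\bar\alpha)^*\mathrm{Th}(B)\cup Z^*v ,
\end{equation}
where $\mathrm{Th}$ is the Thom class. By convexity and the Thom isomorphism, this is independent of the choices and commutes with base change. It has two further properties.
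\begin{itemize}
\item[(A1)] Let $\cF_0\subset\cF'\subset\cF$ correspond to a subbundle $U'\subset U$. Then $c_\cF(v\cup[U'])=c_{\cF'}(v|_{U'})$, where the support condition on $v$ is needed only along $U'$. This also holds when $\cF$ is the pull-back of $\cF'$ to a partial normalization.
\item[(A2)] Let $\cF=\cF_1\oplus\cF_2$. Suppose that $\cF_1$ has no sections on any fiber, that the polar part of $W$ does not involve $\cF_1$, and that the derivative of $W$ along $\cF_1$ vanishes on $\cF_2$. Then $c_\cF=c_{\rm top}(R^1\pi_*\cF_1)\,c_{\cF_2}$.
\end{itemize}
For (A1), restrict $\alpha$ and $\beta$ to $Z^{-1}(U')$. For (A2), add $[0\to R^1\pi_*\cF_1]$ to a presentation for $\cF_2$.

The space of states of a polynomial $w$ is $\cH(w)=H^*_{\{\re w\ge0\}}(\C^n)$. We recall its classical properties (see \cite{FJR}). It lies in degree $n$ and is equivariantly isomorphic to the space of top forms modulo $dw$. It is multiplicative under Thom-Sebastiani sums. Its classes can be supported in a closed cone on which $\re w>0$ away from the origin, and intersection pairs it perfectly with $\cH(-w)$.

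\subsection{Spin curves}

Let $\fM$ be the stack of pointed $S$-curves as in Section~\ref{sec-curves}, except that a twisted point may now have trivial monodromy. Twisted points remain pairwise distinct. For an $S$-torsor $P\to C$, put
\[
\tC=P\times^S\{1,\dots,n\},
\]
with the stack structure at marked points removed. The points of $\tC$ over a point with monodromy $s$ correspond to the variables of $w^s$. We number them by choosing a point of $P$; all constructions are invariant under changing this choice.

The exponent $a$ is a locally constant function on $\tC$, and $\tau$ is an isomorphism between two unions of connected components of $\tC$. For a line bundle $L$ and a rank one local system $\chi$, put
\[
E(L)=L^{a}\ot\tau^*L,\qquad E^T(\chi)=\chi^a\ot\tau_*\chi ,
\]
omitting undefined factors.

A \emph{label} at a twisted point is a pair $(h,y^m)$. Here $h$ is a diagonal symmetry of $f^s$ with $(s,h)\ne(1,1)$, and $y^m$ is a monomial in the variables of $f^s$ fixed by $h$. A label at an ordinary point is a monomial, and we set $s=h=1$ there. The labels define two divisors on $\tC$: the divisor $R$ consists of the points in the sets $F(h)$, and the divisor $D$ has multiplicities $m$.

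A \emph{spin structure} is a line bundle $L$ on $\tC$ with an isomorphism
\begin{equation}\label{eq-spin}
p:E(L)\xrightarrow{\ \sim\ }\omega_{\tC}(R-D).
\end{equation}
At the nodes we use the least stack structure that carries both $P$ and $L$. These objects form a smooth stack $\fS$, proper and quasi-finite over $\fM$.

To compare with the usual notion, put $m_i=-1$ on $F(h)$. Let $\theta$ be obtained from $m+\mathbf 1$ by the inverse exponent matrix of $w^s$. The \emph{sector} of the label is $\gamma=e^{2\pi i\theta}\in G_{w^s}$. For distinct points, \eqref{eq-spin} is a $(G\rtimes S)$-spin structure \cite{FJR,FJR2} with these sectors, written on the coarse curve.

Let $\cF$ be the direct image of $L$ on $C$, with the stack structure at marked points removed. Let $W(x)$ be the trace of $p(x^a\,\tau^*x)$. At generic points this is the polynomial $w$. At a twisted point with $F=F(h)$, the residue of $W$ is
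\[
\rho_F=\sum_{i\in F}p_i\,x_i^{a_i}x_{\tau(i)},
\]
where $p_i$ is the residue of $p$. The $p_i$ define a map from $\fS$ to a toric stack $[\C^F/(\C^*)^F]$ with open point $BG_F$. Here $G_F$ refers to $w^s$.

By (K2), the $h$-isotypic part of $\cH(w^s_F)$ is a line. Let $\cL_h$ be its dual, viewed as a local system on $BG_F$ and extended by zero. It has nontrivial monodromy $h_i^{\pm1}$ around each divisor $p_i=0$, so it is also the derived direct image. Hence the tautological state extends uniquely to an equivariant class $v_h$ on the space of pairs $(p,x)$, with coefficients in $\cL_h$ and support in $\{\re\rho_F\ge0\}$.

Let $\cL$ be the product of the sheaves $\cL_h$. The \emph{virtual class} is
\[
c=c_\cF\Big(\prod v_h\Big)\in H^*(\fS,\cL).
\]
Its degree is $2h^1(L)-2h^0(L)+|R|$. Weight the degrees in \eqref{eq-spin} by the weights of $f$ and apply Riemann-Roch. This shows that the degree is \eqref{eq-degree}.

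\begin{prop}\label{prop-mf}
Let $S=1$, let all points be ordinary and distinct, and let the labels be standard monomials. Then $c$ is, up to sign, the MF class $\phi_g$ of \cite{HPSV} evaluated on the images of the labels under the mirror map.
\end{prop}

\begin{proof}
The image of $y^m$ is the Chern character of a Koszul factorization of the subspace $\{x_j=0:\theta_j=1\}$; see \cite[Sections 3.1--3.2]{HPSV} and \cite{Gue}. Tensoring with it restricts the fundamental matrix factorization to this subspace \cite[Proposition 1.6.3]{PV}. What remains is the two-periodic Koszul complex of a pair $(\alpha,\beta)$ for our line bundles, and $\alpha$ is admissible by its construction \cite[Section 4.2]{PV}.

Up to sign, $\phi_g$ is the localized Chern character of this complex times the Todd class. This product equals the cosection localized class \cite[Proposition 5.10]{CLL}, \cite[Theorem 1.1]{KO}. The cycle class of the latter is the topological Euler class \eqref{eq-class}; see \cite[Appendix]{KL} and \cite{OT}.
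\end{proof}

\subsection{The Schwinger-Dyson equation}

Let $\tilde z$ be one more point of $\tC\setminus R$, corresponding to a variable $y_i$, and consider structures
\[
E(L)\simeq\omega(R+\tilde z-D).
\]
Then $L(-\tilde z)$ and $L(-\tau\tilde z)$ are spin structures. Their new labels are the two monomials of
\[
\partial_if=a_iy_i^{a_i-1}y_{\tau^{-1}(i)}+y_{\tau(i)}^{a_{\tau(i)}} .
\]
On the divisor $\Delta$ where $\tilde z$ lies on $D$, counted with multiplicity, $L$ itself is a spin structure.

\begin{prop}\label{prop-sd}
Omitting the second term if $\tau\tilde z$ is undefined, we have
\[
a_i\,c(L(-\tilde z))+c(L(-\tau\tilde z))+\Delta_*c(L)=0.
\]
\end{prop}

\begin{proof}
The new residue of $W$ is $\rho'=p(\tilde z)\,x(\tilde z)^{a_i}x(\tau\tilde z)$. The class $[\rho'=0]$ vanishes in cohomology with support in $\{\re\rho'\ge0\}$, because it is pulled back from $H^2(\C,\{\re<0\})=0$. On the other hand,
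\[
[\rho'=0]=a_i[x(\tilde z)=0]+[x(\tau\tilde z)=0]+[\Delta].
\]
Multiply by $\prod v_h$ and apply (A1).

It remains to check that the state $v_h$ of $L$ restricts to that of the modified bundle. This needs an argument only where $\tau\tilde z$ passes through a point $j$ of $R$. Let $u=0$ be this locus. The modification replaces $(p_j,x_j)$ by $(u^{a_j}p_j,x'_j)$, where $x_j=ux'_j$. Both states are pulled back from equivariant classes on the space with coordinates $(u,p,x')$, and they agree for $u\ne0$. Their difference therefore comes from cohomology with support in $\{u=0,\ \re\rho_F\ge0\}$. The equations of this set do not involve $p_j$, and $\cL_h$ is acyclic on the $p_j$-line. So this cohomology vanishes.
\end{proof}

\section{Mirror classes}\label{sec-mirror}

\subsection{The Fourier transform}

Let $C$ be smooth. A lift of $P$ to a $K$-cover, with local monodromies given by the labels, is the following data: a rank one local system $\chi$ on $\tC\setminus R$ with monodromies $h$, and a trivialization of $E^T(\chi)$. The flat bundle $V$ is the direct image of $\chi$. The monomials of the labels span the line of insertions $\chi^{-D}=\bigotimes_z\chi_z^{-D(z)}$.

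We use the topological form of Deligne's pairing. Let $M$ be a line bundle on $\tC$ trivialized on $R$. Choose a smooth section that equals $1$ on $R$ and has isolated zeros, and put
\[
\langle\chi,M\rangle=\bigotimes_z\chi_z^{\,\operatorname{ind}_z}.
\]
The zeros of a homotopy between two sections form a $1$-chain in $\tC\setminus R$, unique up to a boundary. Parallel transport along it shows that the line is canonical. It is flat in families and bimultiplicative, and it satisfies
\[
\langle\chi,\mathcal O(z)\rangle=\chi_z,\qquad\langle\chi,E(L)\rangle=\langle E^T(\chi),L\rangle=\C .
\]

Now let $L$ be a spin structure with $D\cap R=\emptyset$. Choose a frame of $L|_R$ in which $p$ has residues $1$. Then \eqref{eq-spin} trivializes $\langle\chi,\omega(R)\rangle\ot\chi^{-D}$. A change of frame by $G_F$ multiplies this trivialization by the character $h$. We choose orientations so that this cancels the action on $\cL_h$.

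Let $\cE$ be the product of $\langle\chi,\omega(R)\rangle^{-1}$ with the lines underlying the $\cL_h$. We obtain an isomorphism
\[
\kappa(L,\chi):\cL\to\operatorname{Hom}(\chi^{-D},\cE)
\]
that does not depend on the frame. Define
\begin{equation}\label{eq-fourier}
\hc(\chi)=\sum_L\kappa(L,\chi)\,c(L),
\end{equation}
where the sum runs over isomorphism classes of spin structures.

Framed spin structures form a torsor under the kernel of $E$ on the generalized Jacobian of $(\tC,R)$. This kernel is the cokernel of $E$ on $H_1(\tC\setminus R,\mathbb Z)$. Its characters are the local systems $\chi$ with $E^T(\chi)$ trivial, and translation multiplies $\kappa(L,\chi)$ by the corresponding character. So \eqref{eq-fourier} is a finite Fourier transform. If $N_0$ is the number of spin structures, its inverse is
\begin{equation}\label{eq-inverse}
c(L)=\frac1{N_0}\sum_\chi\kappa(L,\chi)^{-1}\,\hc(\chi).
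\end{equation}

Formula \eqref{eq-fourier} is a morphism between the direct images on $\fM$ of the coefficient sheaves on $\fS$ and $\fB$, defined over a dense open set. Since $\fB$ is normal, the target is the direct image of its restriction to that set. (The line $\cE$ extends to nodal curves by \eqref{eq-cut} below.) So the morphism extends uniquely to $\fM$ and defines $\hc$ on all of $\fB$. Where the marked points are distinct, the source has the same property, and the transform is an isomorphism.

\begin{lem}\label{lem-B123}
The classes $\hc$ satisfy (B1)--(B3). Hence $\hc=\nu\,\Omega^{\rm sm}$ over smooth curves, for a flat map $\nu:\cD\to\cE$.
\end{lem}

\begin{proof}
Both $c$ and $\kappa$ depend on the monomials only through $D$. This gives (B1) and (B2). If $D$ meets $R$, both sides of (B2) are zero.

The kernel $\kappa$ is unchanged by the modifications in Proposition~\ref{prop-sd}, once the lines of insertions are identified by the trivialization of $E^T(\chi)$. So that proposition transforms into (B3) on the locus $\tilde z\notin R$. Here the two Gysin terms agree because a class of degree two supported on a divisor is determined at its generic points. Finally, restriction to the locus $\tilde z\notin R$ is injective in cohomology, because $\chi^{-1}$ has nontrivial monodromy around each point of $R$. Now apply Proposition~\ref{prop-smooth}.
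\end{proof}

\subsection{Gluing}

Consider a branch of a node with $S$-monodromy $s$. The orbifold weights of $L$ give a sector $\gamma\in G_{w^s}$. Sections of $L$ take values at the node in the fixed space of $\gamma$, and the residue of $W$ is $(w^s)^\gamma$. So after normalization we can insert any state of $\cH((w^s)^\gamma)$ in \eqref{eq-class}.

Call a label \emph{standard} if its monomial is standard. By (K1), such a label has $0\le\theta_j\le1$. It defines a state in its sector,
\[
v_{h,m}=[\,x_j=0\text{ whenever }\theta_j=1\,]\cup v_h .
\]
By (A1), inserting this state is the same as using the label $(h,y^m)$.

\begin{lem}\label{lem-basis}
The map $\nu$ is nonzero on spheres with at most two twisted points. The states $v_{h,m}$ form a basis of $\bigoplus_\gamma\cH((w^s)^\gamma)$.
\end{lem}

\begin{proof}
Take a sphere with two states in opposite sectors and one point labelled $1$. Global sections are then determined by their value at either of the two points. Support the states in cones where the real part of the residue is positive away from $0$. On these supports $\beta+u\bar\alpha$ vanishes only at the origin, for all $0\le u\le1$. Setting $u=0$ shows that this two-point function is the intersection pairing.

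By Lemma~\ref{lem-B123}, on standard labels with elements $h$ and $h^{-1}$ the two-point function is $\nu\eta_k$. Take the socle monomial at one point and $1$ at the other. By (K1), $L$ has degree $-1$ on the components outside $F(h)$. By (A2), the value is the pairing of $v_h$ with $v_{h^{-1}}$, which is nonzero. So $\nu\ne0$ and the Gram matrix is nondegenerate. Hence the states are independent, and (K2) shows that they span.
\end{proof}

In particular the standard labels account for all states of the $A$-model.

\begin{prop}\label{prop-glue}
The classes $\hc$ satisfy (B5), with $\cE$ in place of $\cD$ and $\nu\eta_k$ in place of $\eta_k$.
\end{prop}

\begin{proof}
By (A1), the class of a nodal curve is the class of its normalization $C'$ with the diagonal inserted at the two branches. The diagonal is inverse to the two-point function. Indeed, apply the same formula to a degenerating sphere with two states and two points labelled $1$; its class has degree zero and is constant. By Lemma~\ref{lem-basis},
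\begin{equation}\label{eq-glue}
c_C(\dots)=\sum_{b,b'}\eta^{bb'}\,c_{C'}(\dots,b,b'),
\end{equation}
where $b$ and $b'$ run over standard labels and $(\eta^{bb'})$ is the inverse two-point function.

We must show that the Fourier transform preserves this formula. This is an identity between morphisms of sheaves, so it can be checked on stalks, using a nearby smooth curve $C$. Its neck is an annulus carrying $L$ and $\chi$. The curve $C'$ is obtained by cutting the neck and attaching discs with labels $b$ and $b'$. The two discs also glue to each other along the annulus, and they form a sphere $C_0$.

Compute the Deligne pairings with sections that agree and have no zeros on the annulus. The zeros on $C'$ are then those on $C$ together with those on $C_0$. Hence
\begin{equation}\label{eq-cut}
\cE_{C'}=\cE_C\ot\cE_{C_0},\qquad\kappa_{C'}=\kappa_C\,\kappa_{C_0}.
\end{equation}

Multiply \eqref{eq-glue} by $\kappa_C$ and sum over $L$. The group $G_{w^s}$ acts by regluing $L$ along the neck. Summing over it leaves only the labels whose element $h$ is the monodromy of $\chi$ on the neck. For these labels, $\kappa_{C_0}$ turns the two-point function into its Fourier transform $\nu\eta_k$.

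Finally, the map from spin structures on $C$ with a given sector on the neck to spin structures on $C'$ is a surjection of torsors. The size of its fibers does not depend on the monomials. This gives (B5), with $\iota$ a positive multiple of the isomorphism \eqref{eq-cut}. For a tail the map of torsors is bijective and \eqref{eq-cut} is the identity.
\end{proof}

\subsection{Nonvanishing}

It remains to show that $\nu$ is never zero. We first compute it on a smooth curve without twisted points.

Let $S'$ be the monodromy group of $P$. The components $\tC_i$ of $\tC$, of genus $g_i$, correspond to the variables of $w^{S'}$. The set $F$ of components on which $\chi$ is nontrivial is closed. Let $y^m$ be the socle monomial of $f^{S'}$ restricted to the variables outside $F$.

Define a cycle $\Theta=\prod\Theta_i$ of divisors on $\tC$ as follows.
\begin{itemize}
\item For $i\in F$,let $\Theta_i=\mathbb P^{g_i-1}$ be the canonical linear system.
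\item For $i\notin F$, let $\Theta_i$ be the product of the $2g_i$ loops of a symplectic basis, together with $m_i$ fixed points.
\end{itemize}
Trivialize $\chi$ on the components outside $F$, compatibly with the trivialization of $E^T(\chi)$. On the other components $\omega(-D)$ is trivial. Hence the coefficient line of $\hc$ is trivialized along $\Theta$.

\begin{prop}\label{prop-norm}
With $G_F$ the diagonal group of $w_F^{S'}$, we have
\[
\int_\Theta\hc(\chi)=(-1)^{\sum_{i\in F}g_i}\,|G_F| .
\]
\end{prop}

\begin{proof}
Along $\Theta$ the bundle $L$ has degree $0$ on the components in $F$. By (K1) it has degree $-1$ on the others. By (A2), $c$ is the class of the components in $F$ times the product of the classes $c_{g_i}(R^1\pi_*L_i)$ for $i\notin F$.

Fix $L$ on the components in $F$. For $i\notin F$ the cycle $\Theta_i$ maps with degree one to the Picard variety. Therefore the space of the remaining divisors and bundles maps with degree one to $\prod_{i\notin F}\Pic^{-1}(\tC_i)$. On this space the fiber of $L_i$ at a general point is rationally trivial. The Picard bundle has total Chern class $e^\vartheta$, where $\vartheta$ is the theta divisor. So these factors integrate to $1$.

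On the components in $F$, the isomorphism class $M$ of $L$ runs over the kernel of $E$, and $\kappa$ is the character $\chi(M)$. The remaining sum is a product over the atomic summands of $w_F^{S'}$. It is evaluated in Lemma~\ref{lem-app}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
By Proposition~\ref{prop-norm} and Lemma~\ref{lem-basis}, $\nu\ne0$ when $t=0$ and when $(g,t)=(0,2)$.

Suppose that $\nu$ vanishes on the component of some other smooth $K$-curve $C$. By Lemma~\ref{lem-B123}, $\hc$ vanishes on the smooth curves of this component. By Proposition~\ref{prop-glue}, Lemma~\ref{lem-leaf} and induction on the number of points, it also vanishes on these curves with tails attached.

Join $C$ along all its twisted points to a copy with the opposite orientation, and add three base points. This gives a nodal $K$-curve $b$ without twisted points. Every curve in the fiber of $\overline X_N$ over $b$ has $t$ nodes that cut off $C$ with tails attached. By gluing, $\hc$ vanishes on the finite cover of this fiber that parametrizes such sets of nodes. By (W2), it vanishes on the nearby smooth fibers for every $N$. This contradicts Proposition~\ref{prop-norm}.

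Thus $\nu$ is an isomorphism everywhere. By Lemma~\ref{lem-B123} and Proposition~\ref{prop-glue}, the classes $\nu^{-1}\hc$ satisfy (B1)--(B5). The condition on tails is preserved because $\nu$ is flat. By Theorem~\ref{thm-rec}, these classes are the unique $B$-model of $(w^T,K)$.
\end{proof}

\subsection{Subgroups}

Let $\Gamma\subset G\rtimes S$ contain $J$. A $\Gamma$-spin structure induces a $(G\rtimes S)$-spin structure with the same $\cF$ and $W$. So its virtual class \eqref{eq-class} is a pull-back of $c$, and by Lemma~\ref{lem-basis} every state is a combination of standard labels.

\begin{proof}[Proof of Corollary~\ref{crl-sub}]
Let $\Gamma=G'\rtimes S$. Fix a smooth curve, a cover $P$ and sectors for which $\Gamma$-spin structures exist. Let $C^\circ$ be the complement of the markings. The subscript $P$ will denote twisting by the cover.

The $\Gamma$-spin structures $L'$, rigidified at the markings, form a torsor under $\Lambda'=H^1_c(C^\circ,G'_P)$. The character group of $H^1_c(C^\circ,G_P)$ is $H^1(C^\circ,H_P)$. By Poincar\'e duality, the characters trivial on the image of $\Lambda'$ form the kernel of
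\[
H^1(C^\circ,H_P)\to H^1(C^\circ,(H/G'^T)_P).
\]
These are exactly the covers that come from $\Gamma^T=G'^T\rtimes S$. For such $\chi$, the kernel $\kappa(L',\chi)$ does not depend on $L'$; call it $\kappa(\chi)$. For other $\chi$, the average of its inverse is zero. Averaging \eqref{eq-inverse} and applying Theorem~\ref{thm-main} gives
\begin{equation}\label{eq-sub}
\frac1{|\Lambda'|}\sum_{L'}c(L')=\frac1{N_0}\sum_{\chi\text{ from }\Gamma^T}\kappa(\chi)^{-1}\nu\,\Omega(\chi).
\end{equation}
The averaging step is an identity between morphisms of sheaves, so it extends across the boundary. Therefore \eqref{eq-sub} holds in the cohomology of the compactified space of admissible $S$-covers, with the sums read as push-forwards.
\end{proof}

In the same way, \eqref{eq-inverse} computes the sum of $c(L)$ with any locally constant weight. This covers subgroups that are not semidirect products. It also covers discrete torsion, for which mirror symmetry was predicted in \cite{KS}.

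\appendix
\section{The integral over canonical systems}

Consider one atomic summand of $w_F^{S'}$. In this appendix $n$, $E$, $a_j$ and $q_j$ denote its number of variables, exponent matrix, exponents and weights. The corresponding components of $\tC$ have a common genus $g\ge1$, and $\chi$ is nontrivial on each of them. Let $c_M$ be the virtual class on $(\mathbb P^{g-1})^n$ for the spin structures whose bundle has isomorphism class $M$.

\begin{lem}\label{lem-app}
We have $\displaystyle\sum_M\chi(M)\int c_M=(-1)^{gn}\det E$.
\end{lem}

\begin{proof}
The set $F'$ of indices with $M_j$ trivial is closed. In \eqref{eq-class} we can take $A=\pi_*L$, $B=R^1\pi_*L$, $\beta=0$ and $\alpha=dW$. The components of $\alpha$ outside $F'$ vanish.

The map $\alpha$ is equivariant for scaling with the weights $q_j$. Let $\epsilon$ be the equivariant parameter, let $\ell_j$ be the equivariant first Chern class of $L_j$ at a point, and let $\xi_j$ be the hyperplane class. By \eqref{eq-spin},
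\[
\xi_j=\epsilon-a_j\ell_j-\ell_{\tau(j)} .
\]
Localization shows that $\int c_M$ equals
\[
I(F')=\int\prod_{j\notin F'}\ell_j^{\,g-1}\prod_{j\in F'}\frac{(\ell_j-\epsilon)^g}{\ell_j}.
\]
The second product is a polynomial in $\epsilon$, and the integrand has top degree. So $I(F')$ does not depend on $\epsilon$.

\medskip\noindent\emph{Fermat and chain types.}
The character $\chi$ is nontrivial on the subgroup where $M_j$ is trivial for all $j>1$. On each nontrivial coset of this subgroup the set $F'$ is constant. So the sum equals $I(\{1,\dots,n\})-I(\{2,\dots,n\})$.

Set $\epsilon=1$. In this difference the factor with $j=1$ is $(-1)^g/\ell_1$ plus a polynomial in $\ell_1$ of degree at most $g-2$. The polynomial contributes nothing, since $\xi_1$ occurs only in $\ell_1$.

The coefficient of $\xi_j^{g-1}$ in $1/\ell_j$ is $a_j/(1-\ell_{j+1})^g$, where $\ell_{n+1}=0$. For $j<n$, multiplying by the next factor gives $(-1)^ga_j/\ell_{j+1}$. Repeating this for $j=1,\dots,n$ gives $(-1)^{gn}a_1\cdots a_n$.

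\medskip\noindent\emph{Loop type.}
The only closed sets are the empty set and the whole set. So the sum equals $I(\{1,\dots,n\})-I(\emptyset)$.

Since $\xi_j^g=0$, the quotient $(\ell_{j+1}-\epsilon)^g/\ell_j$ can be replaced by the polynomial
\[
\Pi_j=\frac{(-\xi_j-a_j\ell_j)^g-(-\xi_j)^g}{\ell_j}.
\]
Now set $\epsilon=0$, so that $-\xi=E\ell$. In $\C[\ell]$ we have
\[
(-\xi_j)^g=-\Pi_j\,\ell_j+\ell_{j+1}^{\,g-1}\,\ell_{j+1}.
\]
The determinant of this cyclic system is $(-1)^n\big(\prod\Pi_j-\prod\ell_j^{g-1}\big)$. By the transformation law for residues,
\[
\Res\frac{(-1)^n\big(\prod\Pi_j-\prod\ell_j^{g-1}\big)\,d\ell}{\prod(-\xi_j)^g}=\Res\frac{d\ell}{\prod\ell_j}=1 .
\]
Since $d\xi=(-1)^n\det E\;d\ell$, it follows that $\int\big(\prod\Pi_j-\prod\ell_j^{g-1}\big)=(-1)^{gn}\det E$.
\end{proof}

\end{document}
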